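\documentclass[10pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{question}[theo]{Question}

\title{Rank one deformations and gonality of general abelian varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\setcounter{section}{-1}

\begin{abstract} We give a short proof of Voisin's theorem that the gonality of a very general abelian variety tends to infinity with its dimension $g$. The proof shows that the gonality is at least $g$, and that the orbits of effective zero-cycles of degree $<g$ under rational equivalence are countable. This also improves the bound obtained by Martin. The argument consists in moving the period matrix in rank one directions and applying Stokes' formula on a curve.
\end{abstract}

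\section{Introduction}
The gonality of a complex abelian variety $A$ is the least degree of a nonconstant map to $\mathbb{P}^1$ from the normalization of an irreducible curve in $A$. Answering a question of \cite{bdelu}, Voisin proved in \cite[Theorem 0.1]{voisin} that a very general abelian variety of dimension
\begin{equation}\label{eqvoisin}
g\geq 2^{k-2}(2k-1)+(2^{k-2}-1)(k-2)
\end{equation}
has gonality at least $k+1$. Our purpose is to give a simple proof of this result, in the following stronger form. The type of the polarization is arbitrary throughout.

\begin{theo}\label{theogon} A very general abelian variety of dimension $g\geq k+1$ has gonality at least $k+1$.
\end{theo}

For $k\geq2$, the right hand side of (\ref{eqvoisin}) is at least $2k-1\geq k+1$, so Theorem \ref{theogon} contains Voisin's theorem. (For $k=1$, the latter only says that $A$ contains no rational curve.) The cases $k=2$ and $k=3$ are due to Pirola \cite{pirola} and to Alzati and Pirola \cite{alzatipirola} respectively. For larger $k$, the best earlier bound known to us is $g\geq 2k-2$, which was obtained by Martin \cite{martin} and settled a conjecture made in \cite{voisin}.

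Like these authors, we prove a statement about $0$-cycles. Chow groups are taken with $\mathbb{Q}$-coefficients, and $\{x\}$ is the $0$-cycle defined by a point $x$. An {\it orbit of degree $k$} is a fiber of the map
$$A^k\rightarrow {\rm CH}_0(A),\qquad (x_1,\ldots,x_k)\mapsto \{x_1\}+\ldots+\{x_k\}.$$
It is a countable union of closed algebraic subsets (see \cite[Lemma 10.7]{voisinbook}).

\begin{theo}\label{theoorbit} On a very general abelian variety of dimension $g\geq k+1$, every orbit of degree $k$ is at most countable.
\end{theo}

This contains items (ii), (iii) and (iv) of \cite[Theorem 0.4]{voisin}, whose case $k=1$ is trivial. It also implies Theorem \ref{theogon}. Indeed, if the normalization of a curve in $A$ has a map of degree $d\leq k$ onto $\mathbb{P}^1$, the fibers of this map, pushed forward to $A$ and completed by $(k-d)\{0_A\}$, give uncountably many points of a single orbit.

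Theorem \ref{theoorbit} is in turn a consequence of the following result, in which $k$ is arbitrary. We identify all the tangent spaces of $A$ with $W:=T_{A,0_A}$.

\begin{prop}\label{propspan} Let $A$ be a very general abelian variety of dimension $g$ and $C$ a smooth connected projective curve. Let $f_1,\ldots,f_k:C\rightarrow A$ be morphisms, not all constant, such that $\sum_i\{f_i(c)\}\in{\rm CH}_0(A)$ does not depend on $c\in C$. Then at a general point of $C$, with local coordinate $t$, the vectors $v_i:=df_i/dt$ span a subspace of $W$ of dimension at least $g-1$.
\end{prop}

To deduce Theorem \ref{theoorbit}, observe that an uncountable orbit contains an irreducible projective curve, whose normalization $C$ comes with maps $f_i$ as above. The class of a $0$-cycle determines its sum in $A$ up to torsion, and $C$ is connected, so the morphism $\sum_if_i:C\rightarrow A$ is constant. Thus $\sum_iv_i=0$, and the proposition gives $k-1\geq g-1$, contrary to the assumption.

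The proofs in \cite{pirola}, \cite{alzatipirola}, \cite{voisin}, \cite{martin}, and their extension to higher dimensional orbits in \cite{cmnp}, all specialize $A$ to abelian varieties isogenous to products and project to a factor. The difficulty there is to show that the projected varieties move, and to keep this property through an induction on the dimension. We use neither specialization nor induction. We also do not use (and do not reprove) the other results of \cite{voisin}, on the dimension of orbits and on the Chow ring. In Section \ref{secrankone} we obtain one identity from the rank one deformations of the period matrix. In Section \ref{secproof} we show that, if Proposition \ref{propspan} failed, this identity would make the area form of $C$ exact.

Section \ref{secrankone} adapts known ideas. It is Mumford's argument \cite{mumford} applied to forms on the total space of a family, as in Voisin's infinitesimal invariants of $0$-cycles \cite{voisinsurfaces}, which are applied to abelian varieties in \cite{voisin2026}. The $2$-forms we use are those which give the adjoint forms of Collino and Pirola \cite{collinopirola}, \cite{pirola2}. The closest precedent is the paper \cite{cnp} of Colombo, Naranjo and Pirola, who let a family of $0$-cycles act on the forms of an infinitesimal deformation of $A$, in order to study curves along which $\{2x\}-2\{x\}+\{0_A\}$ vanishes in ${\rm CH}_0(A)$. As far as we know, the argument of Section \ref{secproof} is new.

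\section{Rank one deformations\label{secrankone}}
Fix a polarization type, written as a diagonal integral matrix $\delta$. Let $M$ be a connected component of a fine moduli space of abelian varieties of dimension $g$ with a polarization of type $\delta$ and a level structure. The smooth variety $M$ and the universal family $\mathcal{A}\rightarrow M$ are defined over $\overline{\mathbb{Q}}$ (see \cite[Chapter 7]{git}). Locally for the Euclidean topology, $M$ is an open set of the Siegel space $\mathbb{H}_g$ of symmetric matrices $\tau$ with ${\rm Im}\,\tau>0$, and $\mathcal{A}$ is the family of tori
$$A_\tau=W/(\delta\mathbb{Z}^g+\tau\mathbb{Z}^g),\qquad W=\mathbb{C}^g$$
(see \cite[Chapter 8]{bl}). We say that $A$ is {\it very general} if it is the fiber over a point $m\in M(\mathbb{C})$ lying on none of the countably many proper closed subvarieties defined over $\overline{\mathbb{Q}}$. Evaluation at $m$ then embeds the function field $\overline{\mathbb{Q}}(M)$ in $\mathbb{C}$.

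Let $A=A_{\tau_0}$, $C$ and the $f_i$ be as in Proposition \ref{propspan}.

\begin{lemm}\label{lemumford} There exist a neighborhood $U$ of $\tau_0$ in $\mathbb{H}_g$, a proper holomorphic submersion $\mathcal{C}_U\rightarrow U$ with fiber $C$ over $\tau_0$, and holomorphic extensions $f_i:\mathcal{C}_U\rightarrow\mathcal{A}_U$ over $U$, with the following property. For any embedded holomorphic disc $\Delta\subset U$ through $\tau_0$ and any holomorphic $2$-form $\Omega$ on the total space $\mathcal{A}_\Delta$, one has $\sum_if_i^*\Omega=0$ on the surface $\mathcal{C}_\Delta$.
\end{lemm}
\begin{proof} We spread out a rational equivalence and apply the residue theorem. Fix $o\in C$, and let $L\subset\mathbb{C}$ be a finitely generated extension of $\overline{\mathbb{Q}}(M)$ over which $C$, $o$ and the $f_i$ are defined. As $L$ is countable, there is a point $c\in C(\mathbb{C})$ which is not algebraic over $L$, so that $L(c)$ is the function field of $C$ over $L$. By assumption, we have an equality of cycles
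\begin{equation}\label{eqrat}
N\sum_i\big(\{f_i(c)\}-\{f_i(o)\}\big)=\sum_jn_j\{h(p_j)\},
\end{equation}
where $N>0$, $h:D\rightarrow A$ is a morphism from a smooth projective, possibly disconnected, curve, and $\sum_jn_jp_j$ is the divisor of a rational function $\varphi$ on $D$. These data, including the distinct points $p_j$, are defined over a finitely generated extension $L'\subset\mathbb{C}$ of $L(c)$.

The inclusions $L'\supset L(c)\supset L\supset\overline{\mathbb{Q}}(M)$ correspond to dominant morphisms of $\overline{\mathbb{Q}}$-varieties
$$B\rightarrow\mathcal{C}\stackrel{\pi}{\rightarrow} S\rightarrow M.$$
After shrinking $S$ and $B$, we may assume that these morphisms are smooth, and that $\pi$ is a projective family of connected curves to which $o$ and the $f_i$ extend. We may also assume that $D$ extends to a smooth projective family $\mathcal{D}\rightarrow B$, $h$ to a morphism $\mathcal{D}\rightarrow\mathcal{A}$ over $M$, the $p_j$ to disjoint sections, and $\varphi$ to a rational function with divisor $\sum_jn_jp_j(B)$. Then (\ref{eqrat}) is an equality between formal sums of morphisms $B\rightarrow\mathcal{A}$. The inclusion $L'\subset\mathbb{C}$ gives a complex point of $B$ over $c$. We define $\mathcal{C}_U$ by pulling back $\mathcal{C}$ along a local holomorphic section $U\rightarrow S$ of $S\rightarrow M$ passing through $\pi(c)$.

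Let now $\Delta$ and $\Omega$ be given. As $B\rightarrow\mathcal{C}$ is smooth, a small neighborhood $T$ of $c$ in $\mathcal{C}_\Delta$, with coordinates $(s,t)$, lifts holomorphically to $B$. On the threefold $\mathcal{D}_T$, which $h$ maps to $\mathcal{A}_\Delta$, write
$$\frac{d\varphi}{\varphi}\wedge h^*\Omega=\rho\wedge ds\wedge dt,$$
where $\rho$ is a relative meromorphic $1$-form. On each fiber of $\mathcal{D}_T\rightarrow T$, the form $\rho$ is holomorphic away from the $p_j$, and its residue at $p_j$ is the coefficient of $ds\wedge dt$ in $n_j(h\circ p_j)^*\Omega$. The residue theorem and (\ref{eqrat}) thus give
$$0=\sum_jn_j(h\circ p_j)^*\Omega=N\sum_i\big(f_i^*\Omega-(f_i\circ o\circ\pi)^*\Omega\big)\quad{\rm on}\,\,T.$$
The $2$-forms $(f_i\circ o\circ\pi)^*\Omega$ are pulled back from the disc $\Delta$, hence are zero. So $\sum_if_i^*\Omega$ vanishes on $T$, and therefore on the connected surface $\mathcal{C}_\Delta$.
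\end{proof}

Near any point of $C$, choose coordinates $(t,\tau)$ on $\mathcal{C}_U$ and holomorphic lifts $x_i(t,\tau)\in W$ of the maps $f_i$. For a column vector $w\in W$, the matrix $ww^{\top}$ is symmetric, and we put
$$v_i=\frac{\partial x_i}{\partial t}(t,\tau_0),\qquad
\partial_wx_i=\frac{d}{ds}\Big|_{s=0}x_i(t,\tau_0+s\,ww^{\top}).$$
Both are holomorphic in $t$, and $\partial_wx_i$ is a homogeneous quadratic polynomial in $w$.

\begin{coro}\label{cororankone} For all $w\in W$, one has $\sum_i\partial_wx_i\wedge v_i\in w\wedge W$.
\end{coro}
\begin{proof} We may assume $w\not=0$. Let $\Delta$ be the disc $\tau_0+s\,ww^{\top}$, $|s|<\epsilon$. Then $\mathcal{A}_\Delta$ is the quotient of $W\times\Delta$ by the transformations
$$(z,s)\mapsto\big(z+\delta a+\tau_0b+s(w^{\top}b)w,\,s\big),\qquad a,\,b\in\mathbb{Z}^g.$$
If $\alpha,\,\beta\in W^*$ vanish on $w$, these transformations change the functions $\alpha(z)$ and $\beta(z)$ by constants. Hence $\Omega=d\alpha(z)\wedge d\beta(z)$ descends to $\mathcal{A}_\Delta$. The coefficient of $ds\wedge dt$ in $\sum_if_i^*\Omega$ at $s=0$ is the value of $\alpha\wedge\beta$ on $\sum_i\partial_wx_i\wedge v_i$. By Lemma \ref{lemumford}, this bivector thus belongs to the kernel of $\bigwedge^2W\rightarrow\bigwedge^2(W/\mathbb{C}w)$, which is $w\wedge W$.
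\end{proof}

\section{Proof of Proposition \ref{propspan}\label{secproof}}
We need the following division lemma, an elementary variant of the exactness of the Koszul complex. We write $\iota_\alpha(w\wedge z)=\alpha(w)z-\alpha(z)w$ for the contraction by $\alpha\in W^*$.

\begin{lemm}\label{ledivision} Let $V\subset W$ be a vector subspace of codimension $\geq2$. Let $Q:W\rightarrow\bigwedge^2W$ be a homogeneous quadratic map such that $Q(w)\in(w\wedge W)\cap(V\wedge W)$ for all $w$. Then there is a unique linear map $G:W\rightarrow V$ such that
\begin{equation}\label{eqdivision}
\iota_\alpha Q(w)=\alpha(w)G(w)\quad\text{for all }w\in W,\ \alpha\in V^\perp.
\end{equation}
\end{lemm}
\begin{proof} Let $w\notin V$ and write $Q(w)=w\wedge z$. As $Q(w)$ maps to $0$ in $\bigwedge^2(W/V)$, we have $z\in V+\mathbb{C}w$. So $Q(w)=w\wedge G(w)$ with $G(w)\in V$, and (\ref{eqdivision}) holds on $W\setminus V$. This formula determines $G$, and shows that it is regular on $W\setminus V$ and homogeneous of degree $1$. Since ${\rm codim}\,V\geq2$, $G$ extends to a regular map on $W$, which is then linear.
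\end{proof}

\begin{proof}[Proof of Proposition \ref{propspan}] Let $V\subset W\otimes\mathcal{O}_C$ be the saturation of the subsheaf locally generated by the $v_i$. As $C$ is a smooth curve, $V$ is a holomorphic subbundle, and its fiber $V_t$ contains the $v_i(t)$ at every point. We assume that $V$ has rank $\leq g-2$ and derive a contradiction.

Let $Y={\rm Im}\,\tau_0$, and let $\langle w,v\rangle=w^{\top}Y^{-1}\overline{v}$ be the associated positive definite Hermitian form on $W$. We correct $\partial_wx_i$ in the usual way, by means of the real (or Betti, see \cite{acz}) coordinates $Y^{-1}{\rm Im}\,x_i$, setting
\begin{equation}\label{eqQ}
y_i(w)=\partial_wx_i-\big(w^{\top}Y^{-1}{\rm Im}\,x_i(t,\tau_0)\big)w,\qquad Q_t(w)=\sum_iy_i(w)\wedge v_i.
\end{equation}
If we add a period $\delta a+\tau b$ to $x_i$, both terms in the difference defining $y_i(w)$ increase by $(w^{\top}b)w$. So $y_i(w)$ does not depend on the lift $x_i$. If we change coordinates by $t=t(t',\tau)$, then $y_i(w)$ is modified by a multiple of $v_i$, and $v_i$ is multiplied by $\partial t/\partial t'$. It follows that $Q_t(w)dt$ is a globally defined $\mathcal{C}^\infty$ form on $C$ with values in $\bigwedge^2W$. The only term in (\ref{eqQ}) which is not holomorphic in $t$ is ${\rm Im}\,x_i$, whose derivative with respect to $\overline{t}$ is $-\overline{v}_i/(2\sqrt{-1})$. Hence
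\begin{equation}\label{eqdbarQ}
\frac{\partial Q_t(w)}{\partial\overline{t}}=\frac{1}{2\sqrt{-1}}\,w\wedge\sum_i\langle w,v_i\rangle v_i.
\end{equation}

The map $Q_t$ is homogeneous quadratic in $w$. We have $Q_t(w)\in V_t\wedge W$ by definition, and $Q_t(w)\in w\wedge W$ by Corollary \ref{cororankone}. Lemma \ref{ledivision} thus provides, at every point, a linear map $G_t:W\rightarrow V_t\subset W$. By uniqueness, $G_t$ transforms like $Q_t$ under a change of coordinates, so that
$$\gamma:=({\rm Tr}\,G_t)\,dt$$
is a $1$-form defined on the whole of $C$.

Let us compute $d\gamma$. Near a given point of $C$, choose a nowhere vanishing holomorphic section $\alpha_t$ of $V^\perp$, and a basis of $W$ made of vectors $w$ with $\alpha_t(w)\not=0$. For these vectors, (\ref{eqdivision}) reads
$$G_t(w)=\frac{\iota_{\alpha_t}Q_t(w)}{\alpha_t(w)}.$$
This shows that $\gamma$ is $\mathcal{C}^\infty$. Furthermore, as $\alpha_t$ is holomorphic and $\alpha_t(v_i)=0$, we get from (\ref{eqdbarQ})
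$$\frac{\partial G_t(w)}{\partial\overline{t}}=\frac{1}{2\sqrt{-1}}\sum_i\langle w,v_i\rangle v_i$$
for $w$ in our basis, hence for all $w$. The endomorphism $w\mapsto\langle w,v\rangle v$ has trace $\langle v,v\rangle$, and we conclude that
$$d\gamma=\Big(\sum_i\langle v_i,v_i\rangle\Big)\frac{\sqrt{-1}}{2}\,dt\wedge d\overline{t}.$$
This form is nonnegative, and it is not identically zero because one of the $f_i$ is nonconstant. Thus $\int_Cd\gamma>0$, which contradicts Stokes' formula.
\end{proof}

Theorems \ref{theogon} and \ref{theoorbit} are now proved.

\section{Further discussion}
Theorem \ref{theogon} is optimal for $g=2$ and $g=3$, since $A$ is then isogenous to the Jacobian of a curve of gonality at most $g$.

Proposition \ref{propspan} is optimal for every $g\geq2$. Indeed, let $\Gamma\subset A$ be a smooth curve generating $A$, and let $\alpha,\,\beta$ be independent holomorphic $1$-forms on $A$. The tangent lines to $\Gamma$ along the fiber of $\alpha/\beta:\Gamma\rightarrow\mathbb{P}^1$ over a general $\lambda$ lie in the hyperplane $\alpha=\lambda\beta$. The Galois closure $C$ of this covering, with its maps to $\Gamma$, is thus an example where the $v_i$ do not span $W$. Any loss in Theorem \ref{theoorbit} therefore comes from bounding the dimension of their span by $k-1$. Our argument leaves open the following question.

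\begin{question} Does the gonality of a very general abelian variety of dimension $g$ grow faster than linearly with $g$?
\end{question}

\end{document}
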